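\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Blow-up for discrete Boltzmann equations]
{Blow-up for discrete velocity Boltzmann equations in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

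\begin{abstract}
We consider the Cauchy problem for discrete velocity models of the Boltzmann equation in dimension $d\geq2$. On every large enough cube of the integer lattice we find positive, microreversible collision rates for which some smooth positive solutions blow up in finite time. Hence the conservation laws and the $H$-theorem do not imply global regularity. The singular solution is constructed only in a backward cone, by designing the collision ODE. The finite speed of propagation then carries the singularity to the whole space.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the global regularity problem for the discrete velocity Boltzmann equation
\begin{equation}\label{dvm}
\partial_tf_v+v\cdot\nabla_xf_v=Q_v(f),\qquad v\in V,\quad t\geq0,\quad x\in\R^d.
\end{equation}
Here $V\subset\R^d$ is a finite set and $f_v\geq0$ is the density of particles with velocity $v$. A {\it collision} $\{v,v_*\}\leftrightarrow\{v',v_*'\}$ is formed by four distinct elements of $V$ such that
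\begin{equation}\label{coll}
v+v_*=v'+v_*',\qquad |v|^2+|v_*|^2=|v'|^2+|v_*'|^2 .
\end{equation}
In other words, the two pairs are the diagonals of a rectangle. A {\it model} assigns to each collision a constant rate $A\geq0$, the same in both directions (microreversibility), and
\begin{equation}\label{Q}
Q_v(f)=\sum A\,\big(f_{v'}f_{v_*'}-f_vf_{v_*}\big),
\end{equation}
the sum running over the collisions in which $v$ takes part.

A function $\psi$ on $V$ is a {\it collision invariant} if $\psi(v)+\psi(v_*)=\psi(v')+\psi(v_*')$ for every collision with positive rate. In that case $\sum_v\psi(v)Q_v=0$. By \eqref{coll}, every model conserves mass, momentum and energy. Every model also satisfies the $H$-theorem $\sum_vQ_v(f)\log f_v\leq0$.

We shall use the following terminology.

\begin{defi}\quad
\begin{itemize}
\item A model is {\it normal} if its collision invariants are spanned by $1$, $v_1,\dots,v_d$ and $|v|^2$.
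\item A datum $\varphi=(\varphi_v)_{v\in V}$ is {\it admissible} if it is smooth, nonnegative, and bounded with all its derivatives. By the method of characteristics, it generates a unique maximal solution on some interval $[0,T^*(\varphi))$, which is smooth, nonnegative, and bounded on compact time intervals.
\item This solution {\it blows up} if $T^*(\varphi)<\infty$. Its $L^\infty$ norm then tends to infinity as $t\to T^*(\varphi)$.
\item A model is {\it globally regular} if no admissible datum leads to blow-up.
\end{itemize}
\end{defi}

We briefly review what is known. The theory of \eqref{dvm} goes back to Broadwell \cite{Br}, Godunov and Sultangazin \cite{GS} and Gatignol \cite{Ga}. For solutions depending on a single space variable, Nishida and Mimura \cite{NM} obtained global existence for Broadwell's model and small mass. Crandall and Tartar removed the smallness by means of the $H$-theorem \cite{Ta1}, and Beale \cite{Be} and Bony \cite{Bo1} treated wide classes of models. In dimension $d\geq2$, global smooth solutions are known in perturbative regimes: near the vacuum \cite{Il1,Bo2} and near an equilibrium \cite{Ka}.

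Whether discrete models are globally regular when $d\geq2$ is a long-standing open problem; see the survey \cite{PI}, the book \cite{Ta2} and the introduction of \cite{BF}. Two results come closest to it. Illner \cite{Il2} showed that the supremum of a solution can become much larger than that of its datum. Bressan and Fonte \cite{BF} studied the plane Broadwell model in self-similar variables. They excluded self-similar blow-up for that model, gave a lower bound on the rate of any blow-up, and discussed a possible scenario. To our knowledge, no nonnegative solution blowing up in finite time has been found for any model. We show here that such solutions exist in every dimension $d\geq2$, even for normal models.

We localize in a backward cone, as do Ibrahim, Majdoub and Masmoudi \cite{IMM} for supercritical waves. They insert a tall and narrow step in the datum. In the backward cone above the step the solution is known exactly, because it follows the associated ODE. Nothing needs to be known outside the cone, and supercriticality makes the step cheap. Equation \eqref{dvm} also has a finite speed of propagation, and it is supercritical for $d\geq2$: a step of height $1/T$ and width $T$ has mass of order $T^{d-1}$. However, the ODE $\dot f=Q(f)$ conserves mass, so a step which is flat in all components cannot blow up. Our solution has two nearly flat components, and we design the collisions so that they follow the Riccati equation $\dot\Phi=\Phi^2$. The other components bring the necessary mass to the vertex of the cone. In contrast with \cite{IMM}, we do use the scaling of the equation.

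Several other ideas are borrowed. Choosing the singular solution first and the nonlinearity afterwards is the strategy of Pierre and Schmitt \cite{PS} for reaction-diffusion systems and of Tao \cite{Tao} for defocusing wave systems (see \cite{CIP} for scalar waves). In our problem the nonlinearity must have the rigid form \eqref{Q}, and only finitely many constants are free. We imitate the nonlinearity that we need by chains of fast binary collisions which consume fuel and release waste, as is done for chemical networks in \cite{SSW}. The chains compute Bernstein polynomials in the manner of the Bernoulli factory of Keane and O'Brien \cite{KO}.

Section 2 contains the statements and Section 3 the tools. In Section 4 we solve a reduced system. In Section 5 we realize it by binary collisions and prove the theorems.

The letter $C$ stands for constants whose value may change, subscripts indicate their dependence, and $a\lesssim b$ means $a\leq Cb$. For $z\in\R^2$ we put $z^\perp=(-z_2,z_1)$.

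\section{Main results}

\subsection{Solutions in a backward cone}
A direct computation shows that
\begin{equation}\label{ss}
f_v(t,x)=\frac1{T-t}\;g_v\Big(\frac{x}{t-T}\Big)
\end{equation}
solves \eqref{dvm} if and only if
\begin{equation}\label{profile}
g_v+(\xi-v)\cdot\nabla_\xi\, g_v=Q_v(g),\qquad v\in V.
\end{equation}
When $V\subset[-M,M]^d$, it is enough to solve \eqref{profile} for $\xi\in[-M,M]^d$. This corresponds to the backward cone
$$
\Gamma_T=\big\{(t,x):\ 0\leq t<T,\ |x|_\infty\leq M(T-t)\big\}.
$$

\begin{thm}\label{main1}
There is an integer $M_0$ with the following property. Let $d\geq2$, $M\geq M_0$ and $V=\{-M,\dots,M\}^d$. One can assign a strictly positive rate to every collision in $V$ in such a way that \eqref{profile} has a real analytic solution, with strictly positive components, in a neighborhood of $[-M,M]^d$. The resulting model is normal.
\end{thm}

\subsection{The Cauchy problem}
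These models are not globally regular. In fact, blow-up can be triggered as early as we like by a perturbation which is small for all the conserved quantities and for the entropy.

\begin{thm}\label{main2}
Consider a model given by Theorem \ref{main1}. Let $\varphi$ be an admissible datum which is bounded below by a positive constant, for instance a constant equilibrium. For every $T\in(0,1)$ there is a strictly positive admissible datum $\varphi^T$, equal to $\varphi$ for $|x|\geq CT$, such that
\begin{enumerate}
\item[1)] the solution with datum $\varphi^T$ blows up, and $T^*(\varphi^T)\leq T$;
\item[2)] as long as it exists, this solution is given by \eqref{ss} in $\Gamma_T$;
\item[3)] as $T\to0$, we have $\|\varphi^T-\varphi\|_{L^p}\to0$ for $1\leq p<d$, and
$$
\sum_{v\in V}\int_{\R^d}\Big(\varphi_v^T\log\frac{\varphi_v^T}{\varphi_v}-\varphi_v^T+\varphi_v\Big)\,dx\longrightarrow0 .
$$
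\end{enumerate}
\end{thm}

\begin{rem}
Since only the values of the datum on the base of $\Gamma_T$ matter, the same proof applies on a torus for small $T$.
\end{rem}

\begin{rem}
The rates are produced by the proof. They have very different sizes, and we do not require them to be invariant under translations or rotations of the velocities. Thus the question is settled for the class of all models, and for the class of normal models, but not for a prescribed model such as Broadwell's. We make no claim about the stability of the blow-up, and we do not exclude an earlier singularity outside $\Gamma_T$.
\end{rem}

The situation for large smooth data is summarized below.

\begin{center}
\small
\begin{tabular}{|l|l|}
\hline
Setting & Result\\
\hline
one space variable, models of \cite{Ta1,Be,Bo1} & global regularity\\
\hline
$d=2$, Broadwell's model & no self-similar blow-up \cite{BF}\\
\hline
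$d\geq2$, models of Theorem \ref{main1} & blow-up in finite time\\
\hline
\end{tabular}
\end{center}

\section{Background material}

\subsection{Finite speed of propagation}

\begin{lem}\label{fsp}
Let $V\subset[-M,M]^d$ and $0<t_1<T$. Two $C^1$ solutions of \eqref{dvm} in $\Gamma_T\cap\{t\leq t_1\}$ which agree at $t=0$ are equal.
\end{lem}

\begin{proof}
This set is compact, and it contains the backward characteristics issued from each of its points. Let $\delta(t)$ be the supremum of the difference of the two solutions on its section at time $t$. Integration along characteristics gives $\delta(t)\lesssim\int_0^t\delta(s)\,ds$, whence $\delta=0$.
\end{proof}

\subsection{A first order ODE along rays}
Put $K=[-8,8]^2$ and
$$
U=\big\{\xi\in\C^2:\ |\re\xi_k|<8+r,\ |\im\xi_k|<r,\ k=1,2\big\},\qquad U_\R=U\cap\R^2,
$$
where $r>0$ will be fixed in Section 4. Let $\cH$ be the real Banach algebra of functions which are continuous on $\overline U$, holomorphic in $U$ and real on $U_\R$, with the supremum norm $\|\cdot\|$. Finite families of such functions carry the maximum norm, and $h\geq0$ means that $h$ is nonnegative on $U_\R$.

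Real polynomials are dense in $\cH$. Indeed, $h(\theta\,\cdot)\to h$ as $\theta\nearrow1$, and $h(\theta\,\cdot)$ is holomorphic near $\overline U$, which is a product of two rectangles. Cauchy's formula and Runge's theorem give polynomial approximations. We may take the real parts of their coefficients because $h(\bar\xi)=\overline{h(\xi)}$.

For $v\in K$ we set
$$
L_v=1+(\xi-v)\cdot\nabla_\xi .
$$
For $v\in[-8,8]^d$, the symbol $L_v$ means $L_{(v_1,v_2)}$. This is the operator in \eqref{profile}, acting on functions of $(\xi_1,\xi_2)$.

\begin{lem}\label{ode}
Let $v\in K$ and write $\xi_s=v+s(\xi-v)$.
\begin{enumerate}
\item[1)] Let $a,h\in\cH$ with $\re a\geq\mu>-1$ on $\overline U$. The equation $(L_v+a)y=h$ in $U$ has a unique solution $y\in\cH$, namely
\begin{equation}\label{ray}
y(\xi)=\int_0^1\exp\Big(-\int_s^1a(\xi_\sigma)\,\frac{d\sigma}\sigma\Big)\,h(\xi_s)\,ds .
\end{equation}
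It satisfies $\|y\|\leq\|h\|/(1+\mu)$. If $h$ is nonnegative, or strictly positive, on $U_\R$, then so is $y$.
\item[2)] The operator $\cK_v=L_v^{-1}$ is compact on $\cH$. For each $\theta\in(0,1)$ there is a compact set $U_\theta\subset U$, independent of $v$, such that
\begin{equation}\label{interior}
\|\cK_vh\|\leq\theta\|h\|+\sup_{U_\theta}|h| .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
In terms of $u(s)=s\,y(\xi_s)$, the equation is the ODE
$$
u'(s)+\frac{a(\xi_s)}{s}\,u(s)=h(\xi_s).
$$
A nonzero solution of the homogeneous ODE satisfies $|u(s)|\geq s^{-\mu}|u(1)|$, so it is not $O(s)$ at the origin. This proves uniqueness. The exponential in \eqref{ray} has modulus at most $s^\mu$. Hence \eqref{ray} defines an element of $\cH$ with the stated bound and sign, and a change of variables shows that $s\,y(\xi_s)$ is Duhamel's solution of the ODE.

For 2), let $U_\theta$ be the set of all $\xi_s$ with $v\in K$, $\xi\in\overline U$ and $0\leq s\leq1-\theta$. It is compact, and it lies in $U$ by convexity. Splitting \eqref{ray} at $s=1-\theta$ gives \eqref{interior}. Compactness follows from \eqref{interior} and Montel's theorem.
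\end{proof}

\subsection{Bernstein polynomials}
For $D\geq1$ and $\alpha\in\{0,\dots,D\}^2$, put
$$
B_\alpha^D(\xi)=\prod_{k=1}^2\Big(\frac{9+\xi_k}{18}\Big)^{\alpha_k}\Big(\frac{9-\xi_k}{18}\Big)^{D-\alpha_k}.
$$
These functions form a basis of the polynomials of degree at most $D$ in each variable. Let $\cP_D^+$ be the set of their combinations with nonnegative coefficients. We need the following classical facts \cite{Lo}.
\begin{itemize}
\item We have $\cP_D^+\subset\cP_{D+1}^+$, and all the coefficients of the constant $1$ are strictly positive.
\item An affine function which is nonnegative on $[-9,9]^2$ belongs to $\cP_1^+$.
\item The Bernstein operator $\mathcal B_D$ is linear, fixes constants, and sends nonnegative continuous functions on $[-9,9]^2$ into $\cP_D^+$. For continuous $b$, we have $\mathcal B_Db\to b$ uniformly on $[-9,9]^2$.
\end{itemize}

\subsection{Two lemmas on collisions}
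The first lemma provides collisions whose products have not been used before.

\begin{lem}\label{new}
Let $\Sigma\subset\Q^2$ be finite and let $X\neq a$ be two of its points.
\begin{enumerate}
\item[1)] There is $w\in\Q^2$ with $|w|<1/2$ such that
$$
\{X,a\}\leftrightarrow\{a+w,X-w\}
$$
is a collision and $a+w,\,X-w\notin\Sigma$.
\item[2)] Assume moreover that $a=c+z$ and $b=c+z^\perp$, with $b,c\in\Sigma$ and $z\neq0$. Write $w=w'+w''$ with $w'\in\Q z$ and $w''\in\Q z^\perp$. Then $w$ can be chosen so that, in addition,
$$
\{a+w,a\}\leftrightarrow\{a+w',a+w''\},\qquad \{a+w',b\}\leftrightarrow\{a+w'+z^\perp,c\}
$$
are collisions, and the five points $a+w$, $X-w$, $a+w'$, $a+w''$, $a+w'+z^\perp$ are distinct and lie outside $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first collision, \eqref{coll} means that $w$ lies on the circle $w\cdot(X-a-w)=0$. The orthogonal projections of $X-a$ on rational directions are rational points of this circle, and they accumulate at $0$. For the other two collisions, \eqref{coll} holds because $w'\perp w''$ and $a+w'-c\perp b-c$.

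Each new point is a nonconstant affine function of $w$. So is the difference of any two of them, except for one difference which equals $z^\perp\neq0$. A nonconstant affine function takes a given value at most twice on a circle. Hence only finitely many $w$ have to be avoided.
\end{proof}

\begin{lem}\label{cube}
Let $V=\{-M,\dots,M\}^d$ with $d\geq2$ and $M\geq1$.
\begin{enumerate}
\item[1)] A model on $V$ in which all collisions have positive rates is normal.
\item[2)] Let $P\subset V$ contain both pairs of a collision in $V$ whenever it contains one of them. Assume that $P$ contains $0$ and $\pm ke_1$ for some $k\geq1$, and that no odd integer larger than $1$ divides all the coordinates of all points of $P$. Then $P=V$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two kinds of collisions: the {\it swaps}, in which two velocities exchange one coordinate, and the {\it squares} $\{u\pm ke_j\}\leftrightarrow\{u\pm ke_i\}$, $i\neq j$.

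1) The swaps force an invariant to have the form $\sum_j\psi_j(v_j)$. The squares with $k=1$ then show that all the second differences of all the $\psi_j$ are equal.

2) By the swaps, $P=P_1\times\dots\times P_d$, and $0\in P_j$ for all $j$. Suppose that $x\pm k\in P_j$, with integers $x$ and $k\geq1$. The square centered at $xe_j$ gives
\begin{equation}\label{mid}
x\in P_j\qquad\mbox{and}\qquad\pm k\in P_i\quad\mbox{for all }i\neq j .
\end{equation}
In particular each $P_j$ has at least three elements. By \eqref{mid}, the gap between consecutive elements of $P_j$ is odd. Two adjacent gaps thus have an even sum, and by \eqref{mid} again they are equal. So $P_j$ is an arithmetic progression with an odd step $\rho_j$, and $\pm\rho_j\in P_i$ for $i\neq j$. It follows that all the $\rho_j$ coincide. By assumption they equal $1$, and $\pm1\in P_j$ for all $j$. Finally, if $x\in P_i$ and $|x|<M$, a square centered at $xe_i$ gives $x\pm1\in P_i$.
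\end{proof}

\section{The reduced system}

Let $n$ be a large integer. The {\it main velocities} are the points of
$$
\cM=\{v\in n^{-1}\Z^2:\ |v|\leq1\}.
$$
We single out six of them, $\cS=\{o,o',s_1^+,s_1^-,s_2^+,s_2^-\}$. Let $(\be_c)_{c\in\cM}$ be the canonical basis of $\R^\cM$, and let $\cN$ be the finite set of vectors
$$
-\be_a\quad(a\in\cM),\qquad\quad \be_c-2\be_{c+z}-\be_{c+z^\perp}\quad(c,\,c+z,\,c+z^\perp\in\cM,\ z\neq0).
$$
A vector of the first kind describes the destruction of a particle. One of the second kind describes the creation of a particle at the cost of three others. On $\cH^\cM$ we write $Lg=(L_cg_c)_c$ and $\cK h=(\cK_ch_c)_c$.

\subsection{An exact solution}
We create particles of velocity $c$ at a rate of order $n$ in the window $|\xi-c|<1/n$, where they are heading for the vertex of the cone. The cost is shared among roughly $n^2$ other velocities, so that each of them pays only $O(1/n)$. This count is the reason why two space dimensions are needed.

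\begin{prop}\label{exact}
For $n$ large enough there are an integer $D$, polynomials $\beta_\nu\in\cP_D^+$ $(\nu\in\cN)$ and real polynomials $\bar g_c$ $(c\in\cM)$ such that $\bar g_c\geq1$ on $K$,
\begin{equation}\label{sensors}
\bar g_o=\bar g_{o'}=1,\qquad\bar g_{s_k^\pm}=9\pm\xi_k\quad(k=1,2),
\end{equation}
and
\begin{equation}\label{qbar}
\bar q:=L\bar g=\sum_{\nu\in\cN}\beta_\nu\,\nu-10\sum_{c\in\cM}\be_c .
\end{equation}
\end{prop}

\begin{proof}
For $c\in\cM$, let $Z_c$ be the set of $z\neq0$ such that $c+z$ and $c+z^\perp$ belong to $\cM\setminus\cS$. The conditions $|c+z|\leq1$ and $|c+z^\perp|\leq1$ define two unit discs whose centers are at distance $\sqrt2|c|\leq\sqrt2$. Their intersection contains a disc of radius $1/4$. We can therefore fix $n$ such that
$$
\#Z_c\geq n^2/8\quad\mbox{for all }c\in\cM,\qquad 24n^{-2}(1600n+228)\leq1 .
$$
Let $\bar\nu_c$ be the average of $\be_c-2\be_{c+z}-\be_{c+z^\perp}$ over $z\in Z_c$. Its component of index $c$ equals $1$. Its other components lie in $[-24n^{-2},0]$, and those with index in $\cS\setminus\{c\}$ vanish.

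For $c\in\cS$, define $\bar g_c$ by \eqref{sensors} and put $p_c=L_c\bar g_c+10$. This affine function takes values in $[0,38]$ on $[-9,9]^2$. For $c\notin\cS$, put
$$
b_c(\xi)=400\,n\,\big(1-n|\xi-c|\big)_+,\qquad p_c=\mathcal B_Db_c,
$$
with $D$ so large that $|p_c-b_c|\leq1$ on $K$ for all these $c$. Then every $p_c$ belongs to $\cP_D^+$. At most four of the $b_c$ are nonzero at any point, so
$$
\sum_{c\in\cM}p_c\leq1600n+228\quad\mbox{on }K.
$$

Set $\bar q=\sum_cp_c\bar\nu_c-10\sum_c\be_c$, which has the form required in \eqref{qbar}. For $c\in\cS$ we have $\bar q_c=p_c-10=L_c\bar g_c$. For $c\notin\cS$ we have $\bar q_c\geq b_c-12$ on $K$, and we define
$$
\bar g_c(\xi)=\int_0^1\bar q_c\big(c+s(\xi-c)\big)\,ds .
$$
This is a polynomial and $L_c\bar g_c=\bar q_c$. The mean of $b_c$ on the segment $[c,\xi]$ equals $200/|\xi-c|$ if $|\xi-c|\geq1/n$, and it is at least $200n$ otherwise. Since $|\xi-c|<13$ on $K$, we get $\bar g_c\geq200/13-12>1$ there.
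\end{proof}

From now on $n$ and $\bar g$ are fixed. We choose $r$ so that $\re\bar g_c\geq3/4$ on $\overline U$ for all $c$. With $G=\|\bar g\|+1$ we then have
\begin{equation}\label{bounds}
\re g_c\geq\tfrac12\quad\mbox{and}\quad|g_c|\leq G\quad\mbox{on }\overline U,\qquad\mbox{whenever }\|g-\bar g\|\leq\tfrac14 .
\end{equation}
For such $g$ define $\Xi(g)\in\cH^2$ by
\begin{equation}\label{Xi}
\frac{9\pm\Xi_k(g)}{18}=\frac{g_{s_k^\pm}}{g_{s_k^+}+g_{s_k^-}},\qquad k=1,2 .
\end{equation}
By \eqref{sensors}, $\Xi(\bar g)=\xi$. Hence $\bar g$ solves the {\it reduced system}
$$
Lg=g_o\,g_{o'}\;\bar q\big(\Xi(g)\big).
$$
Like $Q$, its right-hand side is homogeneous of degree two in $g$ and does not depend explicitly on $\xi$. In the variables $(t,x)$, the components $o$ and $o'$ are the flat steps mentioned in the introduction. Both equal the solution $(T-t)^{-1}$ of $\dot\Phi=\Phi^2$.

\subsection{Persistence under perturbation}
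The solution $\bar g$ may be degenerate. We make up for this by leaving finitely many coefficients free.

\begin{prop}\label{persist}
There are a closed ball $\cO\subset\cH^\cM$ with center $\bar g$ and radius at most $1/4$, an integer $D$, a number $\eta>0$, and bounded continuous functions
$$
\lambda_{\alpha,\nu}:\cO\longrightarrow[0,\infty),\qquad\alpha\in\{0,\dots,D\}^2,\quad\nu\in\cN,
$$
with the following property. Put
\begin{equation}\label{R}
R(g)=\sum_{\alpha,\nu}\lambda_{\alpha,\nu}(g)\;g_o\,g_{o'}\,B_\alpha^D\big(\Xi(g)\big)\,\nu .
\end{equation}
If $E:\cO\to\cH^\cM$ is bounded and continuous, and $\|\cK E(g)\|\leq\eta$ on $\cO$, then the system $Lg=R(g)+E(g)$ has a solution in $\cO$.
\end{prop}

\begin{proof}
The map $g\mapsto g-\cK[g_og_{o'}\,\bar q(\Xi(g))]$ is smooth near $\bar g$ and vanishes at $\bar g$. Since $\cK$ is compact, its differential $\mathcal D$ at $\bar g$ is Fredholm of index zero. Polynomials being dense, the range of $\mathcal D$ has a complement made of polynomial vectors. Let $\Pi$ be a bounded projection onto $\ker\mathcal D$, followed by an isomorphism onto this complement. Then $\mathcal D-\Pi$ is invertible.

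Let $q_g=\bar q+L\Pi(g-\bar g)$. This polynomial vector stays in a fixed finite dimensional space and is a continuous affine function of $g$. Increase $D$ so that it bounds all the degrees in this space. In the basis $(B_\alpha^D)$ the constant $10$ has strictly positive coefficients. Hence $10-(L\Pi(g-\bar g))_c\in\cP_D^+$ for all $c$, provided that $g$ lies in a small ball $\cO$. By \eqref{qbar}, and since $-\be_c\in\cN$, we can write
$$
q_g=\sum_{\alpha,\nu}\lambda_{\alpha,\nu}(g)\,B_\alpha^D\,\nu\qquad(g\in\cO)
$$
with nonnegative continuous affine functions $\lambda_{\alpha,\nu}$. With this choice, $R(g)=g_og_{o'}\,q_g(\Xi(g))$.

The map $\mathcal F(g)=g-\cK R(g)$ vanishes at $\bar g$, and its differential there is $\mathcal D-\Pi$. By the inverse function theorem, for some $\eta>0$ it has a continuous right inverse $\mathcal G:\{\|h\|\leq\eta\}\to\cO$. Given $E$ as in the statement, $g\mapsto\mathcal G(\cK E(g))$ is a continuous map from $\cO$ to itself with relatively compact image. By Schauder's theorem it has a fixed point, and this point satisfies $g=\cK(R(g)+E(g))$.
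\end{proof}

\section{The discrete model}

\subsection{Proof of Theorem \ref{main1}}
We build a model in which the main velocities feel the collision term \eqref{R}, up to a small error. The construction depends on integers $m,N\geq1$ and on real numbers $\Lambda\geq1$ and $\varepsilon>0$. They will be chosen in the order $m,\Lambda,N,\varepsilon$. Constants may depend on the objects fixed in Section 4. Apart from that they depend only on their subscripts; in particular they do not depend on $g\in\cO$, on the velocities chosen below, or on $M$ and $d$. We put $\kappa=1/(8G^2)$.

\medskip
\noindent$\bullet$ {\it Construction of the chains.}\\
We write collisions as reactions, keeping in mind that each one also runs backwards. To every pair $(\alpha,\nu)$ we attach a {\it chain}. It starts with the collision
$$
o+o'\to X_1+W,\qquad\mbox{with rate }\ \frac{\lambda_{\alpha,\nu}(g)}{mN},
$$
and goes on with steps $j=1,\dots,J$ of three possible types, where $a,b,c\in\cM$:
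$$
\begin{array}{lll}
\mbox{consumption }\mathsf C(a):&X_j+a\to X_{j+1}+W,&\mbox{rate }\Lambda;\\[3pt]
\mbox{test }\mathsf T(a,b):&X_j+a\to X_{j+1}+W,&\mbox{rate }\Lambda,\\
&X_j+b\to W+W,&\mbox{rate }\Lambda;\\[3pt]
\mbox{production }\mathsf P(b,c):&X_j+b\to X_{j+1}+c,&\mbox{rate }\kappa\Lambda .
\end{array}
$$
The velocities $X_1,\dots,X_J$ are the {\it carriers}. Each occurrence of the letter $W$ stands for a different velocity, called a {\it waste}. We count $X_{J+1}$ as a waste too. The steps are, in this order:
\begin{enumerate}
\item[a)] for $k=1,2$, first $\alpha_k$ tests $\mathsf T(s_k^+,s_k^-)$ and then $D-\alpha_k$ tests $\mathsf T(s_k^-,s_k^+)$;
\item[b)] $m$ identical blocks. If $\nu=-\be_a$, the block is $\mathsf C(a)$. If $\nu=\be_c-2\be_a-\be_b$ with $a=c+z$ and $b=c+z^\perp$, the block is $\mathsf C(a),\mathsf C(a),\mathsf P(b,c)$;
\item[c)] a last step $\mathsf C(o)$.
\end{enumerate}
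Every production step is thus preceded and followed by a consumption step. We take $N$ copies of each chain.

\medskip
\noindent$\bullet$ {\it Construction of the velocities.}\\
We choose the carriers and wastes of all the copies successively in $\Q^2$ by Lemma \ref{new}. At each stage $\Sigma$ consists of $\cM$ and of the velocities already chosen. Part 2) of the lemma serves for the blocks $\mathsf C(a),\mathsf C(a),\mathsf P(b,c)$, whose successive new carriers are $a+w$, $a+w'$ and $a+w'+z^\perp$. Part 1) serves for all the other collisions, the new carrier being $a+w$ when there is one. All the velocities obtained are distinct. The carriers have modulus at most $7/2$ and the wastes at most $4$.

Let $n_*$ be the least common denominator of the coordinates of all these velocities, including the main ones, and set $M_0=4n_*$. Given $d\geq2$ and $M\geq M_0$, choose $\omega=2^in_*$, $i\geq0$, with $4\omega\leq M<8\omega$. We work with
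$$
V'=\omega^{-1}\{-M,\dots,M\}^d\subset[-8,8]^d .
$$
After identifying $\R^2$ with $\R^2\times\{0\}$, this set contains the main velocities, the carriers and the wastes. Its other elements are called {\it idle}. Every collision in $V'$ receives the rate $\varepsilon$. If it belongs to a chain, we add the rate listed above.

We now look for a solution of \eqref{profile} in $\cH^{V'}$. Its main components form a vector $g\in\cO$, and we write the others as $y_v/N$, $v\in V'\setminus\cM$. We first solve for $y$ in terms of $g$.

\medskip
\noindent$\bullet$ {\it The linear system.}\\
The {\it flux} of a collision $u+u_*\to u'+u_*'$ with rate $A$ is $A(g_ug_{u_*}-g_{u'}g_{u_*'})$. Fix one copy of a chain and write $y_j=y_{X_j}$. Multiply its fluxes by $N$, and omit for the moment the terms containing $\varepsilon$ and those which are quadratic in $y$. What remains is
$$
F_0=\frac{\lambda_{\alpha,\nu}(g)}m\,g_og_{o'}
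$$
for the starting collision, and for step $j$
$$
\begin{array}{ll}
\mathsf C(a):&F_j=\Lambda g_ay_j,\\[2pt]
\mathsf T(a,b):&F_j=\Lambda g_ay_j,\qquad F_j'=\Lambda g_by_j,\\[2pt]
\mathsf P(b,c):&F_j=\kappa\Lambda\,(g_by_j-g_cy_{j+1}).
\end{array}
$$
We put $F_j'=0$ if step $j$ is not a test. The equations become
\begin{equation}\label{lin}
L_{X_j}y_j=F_{j-1}-F_j-F_j'\quad(1\leq j\leq J),\qquad L_Wy_W=F_W,
\end{equation}
where $F_W$ is the flux of the collision which creates $W$. Collect these equations for all copies of all chains, and add $L_vy_v=0$ for the idle velocities. We write the result as
$$
\cL_g\,y=\sigma_g ,
$$
where $\sigma_g$ consists of the terms $F_0$. Note that $\sigma_g\geq0$ and $\|\sigma_g\|\leq C$.

\begin{lem}\label{linlem}
Let $g\in\cO$ and $\gamma,h\in\cH^{V'\setminus\cM}$ with $\|\gamma\|\leq1/2$. The system $(\cL_gy)_v+\gamma_vy_v=h_v$ has a unique solution $y\in\cH^{V'\setminus\cM}$. It satisfies
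$$
\|y\|\leq C_m\|h\|,\qquad\|y_X\|\leq C_m\Lambda^{-1}\|h\|\quad\mbox{for every carrier }X,
$$
and $y\geq0$ if $h\geq0$.
\end{lem}

\begin{proof}
Different copies do not interact. In each copy we solve for the carriers in the order $j=1,\dots,J$, using Lemma \ref{ode} and \eqref{bounds}.

Suppose first that neither step $j-1$ nor step $j$ is a production. The equation for $y_j$ is
$$
(L_{X_j}+\gamma_j+\Lambda a_j)\,y_j=h_j+F_{j-1},
$$
where $a_j$ is $g_a$ or $g_a+g_b$. The last term is absent if $j=1$, and otherwise it is the product of $\Lambda y_{j-1}$ and a component of $g$. The operator on the left has a positivity preserving inverse, of norm at most $2/\Lambda$.

Suppose now that step $j$ is $\mathsf P(b,c)$ and step $j+1$ is $\mathsf C(a)$. We solve together the two equations
\begin{align*}
(L_{X_j}+\gamma_j+\kappa\Lambda g_b)\,y_j&=h_j+F_{j-1}+\kappa\Lambda g_c\,y_{j+1},\\
(L_{X_{j+1}}+\gamma_{j+1}+\Lambda g_a+\kappa\Lambda g_c)\,y_{j+1}&=h_{j+1}+\kappa\Lambda g_b\,y_j .
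\end{align*}
The inverses of the operators on the left preserve positivity, and their norms are at most $2/(\kappa\Lambda)$ and $2/\Lambda$. Eliminating $y_{j+1}$, we get an equation of the form $y_j=Hy_j+\tilde h$. Here $\tilde h$ is known, and $H$ preserves positivity and has norm at most $4\kappa G^2=1/2$. A Neumann series gives the solution.

Since $J\leq C_m$, induction on $j$ proves the assertions for the carriers. For a waste or an idle velocity it remains to invert $L_v+\gamma_v$, whose inverse has norm at most $2$. The right-hand side is $h_v$, possibly with an additional term $\Lambda g_ay_j$. This concludes the proof.
\end{proof}

Let $y^0=\cL_g^{-1}\sigma_g$. From now on $F_j$ and $F_j'$ denote the fluxes computed with $y^0$. By Lemma \ref{linlem} they are bounded by $C_m$ in $\cH$. By \eqref{lin} and Cauchy's estimates,
\begin{equation}\label{fast}
\sup_{U_\theta}|F_{j-1}-F_j-F_j'|\leq C_{m,\theta}\,\Lambda^{-1}.
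\end{equation}
Define $F_j^\infty$ and $F_j'^\infty$ as follows. Start from $F_0^\infty=F_0$. At a test $\mathsf T(a,b)$ put
$$
F_j^\infty=\frac{g_a}{g_a+g_b}\,F_{j-1}^\infty,\qquad F_j'^\infty=\frac{g_b}{g_a+g_b}\,F_{j-1}^\infty,
$$
and at any other step put $F_j^\infty=F_{j-1}^\infty$ and $F_j'^\infty=0$. At a test we have $F_j=\frac{g_a}{g_a+g_b}(F_j+F_j')$. Therefore \eqref{fast} and induction give
\begin{equation}\label{fast2}
\sup_{U_\theta}\big(|F_j-F_j^\infty|+|F_j'-F_j'^\infty|\big)\leq C_{m,\theta}\,\Lambda^{-1}.
\end{equation}

In the present approximation, the copy under consideration contributes $S/N$ to $(Q_c)_{c\in\cM}$, where
$$
S=-F_0(\be_o+\be_{o'})-\sum_{\mathsf C(a)}F_j\be_a-\sum_{\mathsf T(a,b)}(F_j\be_a+F_j'\be_b)+\sum_{\mathsf P(b,c)}F_j(\be_c-\be_b).
$$
Let $S^\infty$ be the same expression formed with $F_j^\infty$ and $F_j'^\infty$. The number of tests is $2D$, independently of $m$, so all these limiting fluxes are bounded by $C/m$. Hence the starting collision, the tests and the last step contribute $O(1/m)$ to $S^\infty$. After the tests, by \eqref{Xi}, the limiting flux is
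$$
\frac{\lambda_{\alpha,\nu}(g)}m\;g_og_{o'}\,B_\alpha^D\big(\Xi(g)\big),
$$
and each of the $m$ blocks contributes this flux times $\nu$. Summing over all copies of all chains and recalling \eqref{R}, we obtain
\begin{equation}\label{E12}
\frac1N\sum S=R(g)+E_1(g)+E_2(g),
\end{equation}
where $E_2=N^{-1}\sum(S-S^\infty)$ and, by \eqref{fast2},
\begin{equation}\label{E12b}
\|E_1\|\leq\frac Cm,\qquad\|E_2\|\leq C_m,\qquad\sup_{U_\theta}|E_2|\leq\frac{C_{m,\theta}}\Lambda .
\end{equation}

\medskip
\noindent$\bullet$ {\it The nonlinear system.}\\
We now restore the omitted terms. They are of two kinds. First, there are the reverse fluxes of those collisions of the chains whose two products lie outside $\cM$. After multiplication by $N$ they are quadratic in $y$, with coefficients at most $C\Lambda/N$. A given carrier or waste takes part in at most three collisions of the chains. Second, there are the terms containing $\varepsilon$.

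Separating losses from gains, we can write the equations \eqref{profile} for $v\in V'\setminus\cM$ exactly as
\begin{equation}\label{nonlin}
\cL_g\,y+\gamma(g,y)\,y=\sigma_g+h(g,y).
\end{equation}
Each component of $\gamma$ and $h$ is a polynomial of degree at most two in the components of $g$ and $y$. Its coefficients are nonnegative numbers which depend continuously on $g$, and their sum is at most
$$
\delta:=C\Lambda/N+N(\#V')^3\varepsilon .
$$
On the closed set $\{y\geq0,\ \|y-y^0\|\leq1\}$, which contains $y^0$, the maps $\gamma$ and $h$ are bounded by $C_m\delta$ and are $C_m\delta$-Lipschitz in $y$. Assume that $\delta$ is small enough, depending on $m$. By Lemma \ref{linlem} and the resolvent identity, the map
$$
y\longmapsto\big(\cL_g+\gamma(g,y)\big)^{-1}\big(\sigma_g+h(g,y)\big)
$$
sends this set into itself and is a contraction. Its fixed point $y(g)$ solves \eqref{nonlin}, and
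$$
y(g)\geq0,\qquad\|y(g)-y^0\|\leq C_m\delta .
$$
Moreover $y(g)$ is continuous in $g$. Indeed, $\cL_g-\cL_{\tilde g}$ is a multiplication operator whose norm tends to $0$ as $\tilde g\to g$, and the resolvent identity applies again.

Now insert $y(g)/N$ in the collision terms of the main velocities. Replacing $y^0$ by $y(g)$ in \eqref{E12} and restoring the omitted terms produces an error of norm at most $C_m\Lambda\delta$. Thus
$$
\big(Q_c(g,y(g)/N)\big)_{c\in\cM}=R(g)+E(g),
$$
where $E$ is bounded and continuous on $\cO$. By \eqref{interior} and \eqref{E12b}, for every $\theta\in(0,1)$,
$$
\|\cK E(g)\|\leq\frac Cm+C_m\theta+\frac{C_{m,\theta}}\Lambda+C_m\Lambda\delta .
$$

\medskip
\noindent$\bullet$ {\it Choice of the parameters.}\\
We choose $m$, then $\theta$, then $\Lambda$, so that each of the first three terms is at most $\eta/4$. Next we choose $N$ so that $C\Lambda/N$ is less than half of the value of $\delta$ required for the contraction and for $C_m\Lambda\delta\leq\eta/4$. We can now select the velocities, and this fixes $M_0$. Finally, for given $d$ and $M$, we take $\varepsilon$ small enough for both requirements on $\delta$ to hold.

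Proposition \ref{persist} provides $g\in\cO$ such that $Lg=R(g)+E(g)$. For this particular $g$, the $\lambda_{\alpha,\nu}(g)$ are nonnegative numbers. They define a model on $V'$ with constant and strictly positive rates. Setting $g_v=y_v(g)/N$ for $v\notin\cM$, we obtain a nonnegative solution of \eqref{profile} in $\cH^{V'}$.

\medskip
\noindent$\bullet$ {\it Strict positivity.}\\
Let $P'$ be the set of $v\in V'$ such that $g_v>0$ on $U_\R$. By \eqref{bounds} it contains $\cM$. For $v\notin\cM$, equation \eqref{profile} reads
$$
(L_v+a_v)\,g_v=\sum A\,g_{v'}g_{v_*'},\qquad a_v=\sum A\,g_{v_*},
$$
and $\re a_v\geq-1/2$ by \eqref{bounds} and the bound on $\gamma$. By Lemma \ref{ode}, $P'$ contains both pairs of a collision as soon as it contains one of them. Following the chains, we see that it contains all the carriers and wastes.

The set $P=\omega P'$ contains $0$ and $\pm\omega e_1$. Suppose that an odd integer $\rho$ divides all the coordinates of its points. Then $\rho$ divides $\omega$, hence $n_*$, and it divides the coordinates of $n_*v$ for every main velocity, carrier or waste $v$. The minimality of $n_*$ forces $\rho=1$. By Lemma \ref{cube}, $P'=V'$.

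To finish, dilate the velocities by $\omega$ and keep the rates. The functions
$$
\xi\longmapsto g_{v/\omega}(\xi_1/\omega,\,\xi_2/\omega),\qquad v\in\{-M,\dots,M\}^d,
$$
are real analytic and strictly positive in a neighborhood of $[-M,M]^d$, and they solve \eqref{profile} there. The model is normal by Lemma \ref{cube}.\qed

\subsection{Proof of Theorem \ref{main2}}
Let $g$ be the profile given by Theorem \ref{main1}. Choose a smooth function $0\leq\chi\leq1$, equal to $1$ on $[-M,M]^d$ and compactly supported in the neighborhood where $g$ is defined. Set
$$
\varphi_v^T(x)=\frac1T\,(\chi g_v)\Big(-\frac xT\Big)+\Big(1-\chi\Big(-\frac xT\Big)\Big)\varphi_v(x).
$$
This datum is admissible and strictly positive. It equals $\varphi$ for $|x|\geq CT$, and it agrees with \eqref{ss} on the base of $\Gamma_T$. Assertion 2) now follows from Lemma \ref{fsp}. In particular the corresponding solution satisfies
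$$
f_v(t,0)=\frac{g_v(0)}{T-t}\qquad\mbox{for }0\leq t<\min\big(T,T^*(\varphi^T)\big).
$$
Since $g_v(0)>0$, we must have $T^*(\varphi^T)\leq T$. This proves 1).

Finally, $\varphi^T$ differs from $\varphi$ on a set of measure $O(T^d)$, where it is $O(1/T)$. Hence $\|\varphi^T-\varphi\|_{L^p}\lesssim T^{d/p-1}$, and the relative entropy is $O\big(T^{d-1}\log(2/T)\big)$. Both tend to zero under the assumptions of 3).\qed

\begin{thebibliography}{99}

\bibitem{Be} J.~T. Beale, {\it Large-time behavior of discrete velocity Boltzmann equations}, Comm. Math. Phys. {\bf 106} (1986), 659--678.

\bibitem{Bo1} J.-M. Bony, {\it Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles, 1987.

\bibitem{Bo2} J.-M. Bony, {\it Existence globale \`a donn\'ees de Cauchy petites pour les mod\`eles discrets de l'\'equation de Boltzmann}, Comm. Partial Differential Equations {\bf 16} (1991), 533--545.

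\bibitem{BF} A. Bressan and M. Fonte, {\it On the blow-up for a discrete Boltzmann equation in the plane}, Discrete Contin. Dyn. Syst. {\bf 13} (2005), 1--12.

\bibitem{Br} J.~E. Broadwell, {\it Shock structure in a simple discrete velocity gas}, Phys. Fluids {\bf 7} (1964), 1243--1247.

\bibitem{CIP} M. Cadiot, A.~D. Ionescu and S. Palasek, {\it Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{Ga} R. Gatignol, {\it Th\'eorie cin\'etique des gaz \`a r\'epartition discr\`ete de vitesses}, Lecture Notes in Physics {\bf 36}, Springer, 1975.

\bibitem{GS} S.~K. Godunov and U.~M. Sultangazin, {\it On discrete models of the kinetic Boltzmann equation}, Russian Math. Surveys {\bf 26} (1971), no.~3, 1--56.

\bibitem{IMM} S. Ibrahim, M. Majdoub and N. Masmoudi, {\it Well- and ill-posedness issues for energy supercritical waves}, Anal. PDE {\bf 4} (2011), 341--367.

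\bibitem{Il1} R. Illner, {\it Global existence results for discrete velocity models of the Boltzmann equation in several dimensions}, J. M\'ec. Th\'eor. Appl. {\bf 1} (1982), 611--622.

\bibitem{Il2} R. Illner, {\it Examples of non-bounded solutions in discrete kinetic theory}, J. M\'ec. Th\'eor. Appl. {\bf 5} (1986), 561--571.

\bibitem{Ka} S. Kawashima, {\it Global existence and stability of solutions for discrete velocity models of the Boltzmann equation}, in: Recent Topics in Nonlinear PDE, North-Holland, 1984, 59--85.

\bibitem{KO} M.~S. Keane and G.~L. O'Brien, {\it A Bernoulli factory}, ACM Trans. Model. Comput. Simul. {\bf 4} (1994), 213--219.

\bibitem{Lo} G.~G. Lorentz, {\it Bernstein Polynomials}, 2nd ed., Chelsea, 1986.

\bibitem{NM} T. Nishida and M. Mimura, {\it On the Broadwell's model for a simple discrete velocity gas}, Proc. Japan Acad. {\bf 50} (1974), 812--817.

\bibitem{PS} M. Pierre and D. Schmitt, {\it Blowup in reaction-diffusion systems with dissipation of mass}, SIAM J. Math. Anal. {\bf 28} (1997), 259--269.

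\bibitem{PI} T. P{\l}atkowski and R. Illner, {\it Discrete velocity models of the Boltzmann equation: a survey on the mathematical aspects of the theory}, SIAM Rev. {\bf 30} (1988), 213--255.

\bibitem{SSW} D. Soloveichik, G. Seelig and E. Winfree, {\it DNA as a universal substrate for chemical kinetics}, Proc. Natl. Acad. Sci. USA {\bf 107} (2010), 5393--5398.

\bibitem{Tao} T. Tao, {\it Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE {\bf 9} (2016), 1999--2030.

\bibitem{Ta1} L. Tartar, {\it Existence globale pour un syst\`eme hyperbolique semi lin\'eaire de la th\'eorie cin\'etique des gaz}, S\'eminaire Goulaouic--Schwartz, 1975--1976.

\bibitem{Ta2} L. Tartar, {\it From Hyperbolic Systems to Kinetic Theory: A Personalized Quest}, Springer, 2008.

\end{thebibliography}

\end{document}
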